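\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\title{Simplicity of the Singular Spectrum of Random Jacobi Matrices\\ with Arbitrary Disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\sloppy

\begin{abstract}
We study the spectral multiplicity of Jacobi matrices whose diagonal entries are independent random variables, with no regularity assumption on their distributions. We prove that on $\Z^d$, in every dimension, the singular spectrum is almost surely simple. In particular, all eigenvalues of the Anderson--Bernoulli model are almost surely simple. On any graph of bounded degree, we show that a finite singular multiplicity larger than one can only come from finitely supported eigenfunctions. On $\Z^d$, we exclude infinite multiplicity by a unique continuation theorem: almost surely, at every energy, every non-zero solution of the eigenvalue equation is non-zero on a set of positive density.
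\end{abstract}

\section{Introduction}
This paper concerns the multiplicity of the singular spectrum of Jacobi matrices on graphs. Let $G$ be a graph of bounded degree with a countable vertex set $V$. Given a bounded family of positive weights $a_{xy}=a_{yx}$ on the edges and real numbers $\{b_x\}_{x\in V}$, set
\begin{equation}\label{op_eq}
(Ju)(x)=\sum_{y\sim x}a_{xy}u(y)+b_xu(x).
\end{equation}
This operator is self-adjoint in $\ell^2(V)$ on the domain of multiplication by $b$. By a \emph{solution at energy $E\in\R$} we mean any real function $u$ on $V$, of arbitrary growth, which satisfies
\begin{equation}\label{ev_eq}
Ju=Eu.
\end{equation}
Its support $\supp u$ is the set on which it does not vanish. We write $N_J$ for the multiplicity function of $J$, and say that the singular spectrum is \emph{simple} if $N_J=1$ almost everywhere with respect to the singular part of the spectral measure.

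On the line, the singular spectrum is always simple. This is a theorem of Kac \cite{Kac}. Gilbert \cite{G} derived it from the subordinacy theory of \cite{GP}, and Simon \cite{Sim3} from rank one perturbations. Much of the later work asks what is left of it on other graphs. Simonov and Woracek \cite{SW} computed the singular multiplicity on star graphs. Levi \cite{Lev} extended subordinacy theory to star-like graphs, which consist of a finite graph with $m$ half-lines attached, and bounded the singular continuous multiplicity by $m$. Levi and Malinovitch \cite{LM} improved the bound to $m-1$ and showed that this is sharp. In higher dimensions there is no bound at all: on $\Z^2$, with $a\equiv1$ and $b_x=x_1+x_2$, every integer is an eigenvalue of infinite multiplicity.

Randomness is expected to restore simplicity. When the $b_x$ are independent and have absolutely continuous distributions, this was proved by Simon \cite{Sim1} for the point spectrum and by Jak\v{s}i\'c and Last \cite{JL} for the whole singular spectrum. Klein and Molchanov \cite{KM} gave another proof for eigenvalues in the localized regime. These arguments average over one or two of the $b_x$, and they break down for distributions with atoms. The basic example is the Anderson--Bernoulli model, in which $b_x$ takes two values. It is known to have pure point spectrum near the spectral edge \cite{DS,LZ,LLZ}, but we know of no result on the simplicity of its eigenvalues when $d\geq2$. For mean-field random matrices with discrete entries, the analogous question was settled by Tao and Vu \cite{TV}.

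We assume only that the disorder does not degenerate. The weights $a_{xy}$ are fixed, the $b_x$ are independent, and there are $\kappa>0$ and real numbers $\tau_x$ such that
\begin{equation}\label{nd_eq}
\kappa\leq\PP(b_x>\tau_x)\leq1-\kappa\qquad\text{for all }x\in V.
\end{equation}
This holds for every non-constant i.i.d.\ potential. It also holds for an arbitrary fixed potential perturbed by $\pm\epsilon_x$ with independent fair signs, however fast the numbers $\epsilon_x>0$ decay. The main result is the following.

\begin{theorem}\label{main_thm}
Let $G=\Z^d$, $d\geq1$, and assume \eqref{nd_eq}. Then almost surely the singular spectrum of $J$ is simple. In particular, almost surely every eigenvalue of $J$ is simple.
\end{theorem}

No localization is assumed, and the theorem covers all energies and all disorder strengths. For i.i.d.\ potentials we also show that the absolutely continuous spectrum can only have infinite multiplicity (Proposition \ref{ac_prop}), so the multiplicity of the Anderson model is determined by its spectral type.

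On a general graph, atoms in the distribution can produce multiple eigenvalues with finitely supported eigenfunctions. Our second result says that this is the only way to obtain a finite multiplicity larger than one.

\begin{theorem}\label{graph_thm}
Let $G$ be any graph of bounded degree, and assume \eqref{nd_eq}. Almost surely, for almost every $E$ with respect to the singular part of the spectral measure, one of the following holds: $N_J(E)=1$; $N_J(E)=\infty$; or $E$ is an eigenvalue all of whose eigenfunctions are finitely supported.
\end{theorem}

In particular, on a star-like graph the singular continuous spectrum is almost surely simple, whatever the number of half-lines.

To rule out infinite multiplicity on $\Z^d$ we need to know where solutions can vanish. There is no deterministic unique continuation on the lattice. For example, when $a\equiv1$ and $b\equiv0$ on $\Z^2$, the function which equals $(-1)^{x_1}$ on the diagonal and vanishes elsewhere is a solution at $E=0$. Our third result shows that such thin solutions disappear in a random potential. Let $B_L=[-L,L]^d\cap\Z^d$, and let $\mathcal P_{L,t}$ be the set of pairs $(x,y)\in B_L\times B_L$ with $|x-y|_\infty\leq tL$.

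\begin{theorem}\label{uc_thm}
Let $G=\Z^d$, $d\geq2$, and assume \eqref{nd_eq}. There are $\delta,C>0$, depending only on $d$ and $\kappa$, such that almost surely the following hold for every $E\in\R$.
\begin{enumerate}
\item For every $R$ there is $L_0$ such that every solution $u$ at energy $E$ which does not vanish identically on $B_R$ satisfies $|B_L\cap\supp u|\geq\delta L^d$ for all $L\geq L_0$.
\item For every $t\in(0,1)$, with the supremum taken over all solutions at energy $E$,
\[
\limsup_{L\to\infty}\ L^{-2d}\sup_u\ \#\{(x,y)\in\mathcal P_{L,t}:u(x)=0,\ u(y)\neq0\}\leq Ct^{d+1}.
\]
\end{enumerate}
\end{theorem}

Since $|\mathcal P_{L,t}|$ is of order $t^dL^{2d}$, the second part says that on large scales the zero set behaves like a set whose boundary is of surface order.

The closest earlier results are the unique continuation estimates for random potentials on $\Z^2$ of Ding and Smart \cite{DS} and Li \cite{Li}, which build on \cite{BLMS}, and the deterministic estimate of Li and Zhang \cite{LZ} on $\Z^3$. Those estimates are quantitative, in that they count sites where a solution is not too small. Theorem \ref{uc_thm} only concerns exact zeros, but it gives the full exponent $d$ in every dimension, and at all energies simultaneously. We borrow from \cite{BLMS,DS,LZ} the idea of solving the equation one diagonal layer at a time and of following the support along cones.

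The mechanism behind Theorems \ref{main_thm} and \ref{graph_thm} is as follows. Suppose that the singular spectrum is degenerate at $E$, and change one entry $b_x$. The generalized eigenfunctions which vanish at $x$ survive, so $E$ stays in the singular spectrum, and its multiplicity drops by one. If $x$ is far away, this should be invisible to any measurable property of the potential, an idea familiar from percolation theory \cite{LS}. The difficulty is that $x$ has to be chosen in the support of the eigenfunctions, so that many potentials may be sent to the same one. We show that this overcounting is bounded. If the multiplicity is infinite, a drop by one tells us nothing. In that case we show that such changes create more zeros than Theorem \ref{uc_thm} allows.

Section 2 sets up the spectral kernels and describes the effect of changing one entry. Theorems \ref{graph_thm}, \ref{uc_thm} and \ref{main_thm} are proved in Sections 3, 4 and 5. Section 6 contains consequences, examples and open questions.

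\section{Preliminaries}
\subsection{Spectral Kernels}
Fix numbers $c_x>0$ with $\sum_xc_x=1$. Let $\mu_{xy}$ be the spectral measure of $\delta_x$ and $\delta_y$. Put $\mu=\sum_xc_x\mu_{xx}$, let $\mu_s$ be its singular part, and define
\[
K_E(x,y)=\frac{d\mu_{xy}}{d\mu}(E).
\]
For a real positive semi-definite kernel $K$ on $V$, let $F(K)$ be the linear span of its columns, and write
\[
\rank K=\dim F(K),\qquad w(K)=\sum_xc_xK(x,x),\qquad\Sigma(K)=\{x:K(x,x)>0\}.
\]
We use the following standard facts (see \cite[Chapter 7]{BS} and \cite[Section 4]{Lev}). For $\mu$-almost every $E$, the kernel $K_E$ is real and positive semi-definite, $w(K_E)=1$, the space $F(K_E)$ consists of solutions at energy $E$, and $N_J(E)=\rank K_E$. If $E$ is an eigenvalue, then $K_E$ is a multiple of the kernel of the eigenprojection.

Write $K(x,y)=\langle p_x,p_y\rangle$ with vectors $p_x$ in a real Hilbert space. Two sites of $\Sigma(K)$ are \emph{parallel} if their vectors are proportional. This is an equivalence relation, and we denote the class of $x$ by $[x]$. An element of $F(K)$ which vanishes at $x$ vanishes on all of $[x]$. For $x\in\Sigma(K)$ define
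\[
(\Pi_xK)(y,z)=K(y,z)-\frac{K(y,x)K(x,z)}{K(x,x)},
\]
and let $\Pi_xK=K$ for $x\notin\Sigma(K)$. This is the Gram kernel of the projections of the vectors $p_y$ onto $p_x^\perp$. Hence, for $x\in\Sigma(K)$,
\begin{equation}\label{proj_eq}
\rank\Pi_xK=\rank K-1,\qquad\Sigma(\Pi_xK)=\Sigma(K)\setminus[x],\qquad w(\Pi_xK)\leq w(K).
\end{equation}
If $w(K)<\infty$, the positive operator $\sum_yc_y\langle p_y,\cdot\rangle p_y$ has trace $w(K)$, and $w(K)-w(\Pi_xK)$ is at most its largest eigenvalue. Therefore
\begin{equation}\label{weight_eq}
\inf_xw(\Pi_xK)>0\qquad\text{whenever }\rank K\geq2.
\end{equation}

\subsection{Changing One Entry}
The next lemma restates the rank one theory that also underlies \cite{Sim1,JL}.

\begin{lemma}\label{flip_lemma}
Let $J'=J+\lambda\langle\delta_x,\cdot\rangle\delta_x$ with $\lambda\in\R\setminus\{0\}$. Let $\sigma$ be a finite measure with $\mu_s,\mu_s'\ll\sigma$, and let $K,K'$ be the kernels formed by the densities of $(\mu_{yz})_s$ and $(\mu'_{yz})_s$ with respect to $\sigma$. Then $\sigma$-almost everywhere
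\[
\Pi_xK=\Pi_xK'\qquad\text{and}\qquad K(x,x)K'(x,x)=0.
\]
\end{lemma}
\begin{proof}
The cyclic subspace $\mathcal H_x$ generated by $\delta_x$ is the same for $J$ and $J'$, and the two operators agree on $\mathcal H_x^\perp$. The projection of $\delta_y$ onto $\mathcal H_x$ is $g_y(J)\delta_x$, where $g_y=d\mu_{xy}/d\mu_{xx}$. So the projections of $\delta_y$ and $\delta_z$ onto $\mathcal H_x^\perp$ have spectral measure $\mu_{yz}-g_yg_z\mu_{xx}$. The singular part of this measure has density $(\Pi_xK)(y,z)$. The same computation applies to $J'$, which proves the first identity. The second is the Aronszajn--Donoghue theorem, according to which $(\mu_{xx})_s$ and $(\mu'_{xx})_s$ are mutually singular (see \cite{Sim2}).
\end{proof}

\subsection{Reduction to Coin Tosses}\label{coin_sec}
We use a simple form of the Bernoulli decomposition of \cite{AGKW}. Let $\beta_x^0$ and $\beta_x^1$ have the law of $b_x$ conditioned on $b_x\leq\tau_x$ and on $b_x>\tau_x$, respectively. Let $\omega_x\in\{0,1\}$ satisfy $\PP(\omega_x=1)=\PP(b_x>\tau_x)$, and take all these variables independent. Then $(\beta_x^{\omega_x})_{x\in V}$ has the law of $b$. In Sections 3--5 we condition on the $\beta$'s. Thus
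\[
b_x=\beta_x^{\omega_x},\qquad\beta_x^0\neq\beta_x^1\text{ are fixed numbers},\qquad\kappa\leq\PP(\omega_x=1)\leq1-\kappa.
\]
We call the $\omega_x$ \emph{coins}, and write $\omega^x$ for the configuration with the coin at $x$ reversed. All densities below are defined as limits of ratios over dyadic intervals, so they are jointly Borel in the potential and the energy.

On $\{0,1\}^V\times\R$ consider the measure $d\nu=d\mu_s^\omega(E)\,d\PP(\omega)$, whose mass is at most one. We regard $K=K_E^\omega$, $N=\rank K$ and $\Sigma=\Sigma(K)$ as functions on this space. By \eqref{weight_eq}, up to a null set $\{N\geq2\}$ is the union over $\epsilon>0$ of the sets
\[
D_\epsilon=\{(\omega,E):w(\Pi_xK)\geq\epsilon\text{ for all }x\}.
\]

Let $W\subset V$ be finite, and write $\omega=(\eta,\xi)$, where $\eta$ lists the coins in $W$ and $\xi$ the others. Put $\sigma_\xi=\sum_\eta\mu_s^{(\eta,\xi)}$. For fixed $(\xi,E)$, let
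\[
w(\eta)=\frac{d\mu_s^{(\eta,\xi)}}{d\sigma_\xi}(E),\qquad K^\eta=w(\eta)K_E^{(\eta,\xi)},
\]
with $K^\eta=0$ if $w(\eta)=0$. Then $w(K^\eta)=w(\eta)$, and for every Borel function $f\geq0$,
\begin{equation}\label{disint_eq}
\int f\,d\nu=\iint\sum_\eta\PP(\eta)\,w(\eta)\,f(\eta,\xi,E)\,d\sigma_\xi(E)\,d\PP(\xi).
\end{equation}
By Lemma \ref{flip_lemma}, for $\sigma_\xi$-almost every $E$, all $\eta$ and all $x\in W$,
\begin{equation}\label{rule_eq}
K^{\eta^x}=\Pi_xK^\eta\ \text{ if }x\in\Sigma(K^\eta),\qquad K^{\eta^x}=K^\eta\ \text{ if }x\notin\Sigma(K^\eta)\cup\Sigma(K^{\eta^x}).
\end{equation}
Since $\PP(\eta)\leq\kappa^{-1}\PP(\eta^x)$, it follows that
\begin{equation}\label{transport_eq}
\PP(\eta)w(\eta)\leq(\kappa\epsilon)^{-1}\,\PP(\eta^x)w(\eta^x)\qquad\text{if }(\eta,\xi,E)\in D_\epsilon\text{ and }x\in W\cap\Sigma(K^\eta).
\end{equation}

\section{Proof of Theorem \ref{graph_thm}}
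Fix a finite set $W$ and a pair $(\xi,E)$ for which \eqref{rule_eq} holds. For $\eta\in\{0,1\}^W$ let
\[
S(\eta)=W\cap\Sigma(K^\eta),\qquad n(\eta)=|S(\eta)|,\qquad R(\eta)=\{y\in W:y\in S(\eta^y)\},
\]
and
\[
\Phi(\eta)=\sum_{y\in R(\eta)}\frac1{n(\eta^y)}.
\]
Thus $R(\eta)$ is the set of sites at which reversing the coin creates a new generalized eigenfunction. It is disjoint from $S(\eta)$. If every configuration $\zeta$ splits a unit mass equally among the configurations $\zeta^y$, $y\in S(\zeta)$, then $\Phi(\eta)$ is the mass that $\eta$ receives.

\begin{claim}\label{mean_claim}
$\int\Phi\,d\nu\leq\kappa^{-1}$.
\end{claim}
\begin{proof}
If $y\in R(\eta)$, then $K^\eta=\Pi_yK^{\eta^y}$, so $w(\eta)\leq w(\eta^y)$. Substituting $\zeta=\eta^y$,
\[
\sum_\eta\PP(\eta)w(\eta)\Phi(\eta)\leq\kappa^{-1}\sum_\zeta\PP(\zeta)w(\zeta)\sum_{y\in S(\zeta)}\frac1{n(\zeta)}\leq\kappa^{-1}\sum_\zeta\PP(\zeta)w(\zeta).
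\]
Now integrate, using \eqref{disint_eq}.
\end{proof}

This bounds $\Phi$ at typical configurations. We need a bound at their neighbors, which may be far from typical. It comes from comparing the four corners of a square in $\{0,1\}^W$.

\begin{claim}\label{square_claim}
Let $x,y\in R(\zeta)$ with $y\notin S(\zeta^x)$. Then $y\in R(\zeta^x)$ and $n(\zeta^{xy})\leq n(\zeta^x)+n(\zeta^y)$.
\end{claim}
\begin{proof}
Note that $x\neq y$. Suppose that $y\notin S(\zeta^{xy})$. By \eqref{rule_eq}, $K^{\zeta^{xy}}=K^{\zeta^x}$. Then $x\in S(\zeta^{xy})$, and
\[
K^{\zeta^y}=\Pi_xK^{\zeta^{xy}}=\Pi_xK^{\zeta^x}=K^\zeta.
\]
This is impossible, since $y\in S(\zeta^y)\setminus S(\zeta)$. So $y\in S(\zeta^{xy})$, that is, $y\in R(\zeta^x)$, and $K^{\zeta^x}=\Pi_yK^{\zeta^{xy}}$.

As $x\in S(\zeta^x)$, \eqref{proj_eq} shows that $x$ lies in $S(\zeta^{xy})$ and is not parallel to $y$ for the kernel $K^{\zeta^{xy}}$. In particular $K^{\zeta^y}=\Pi_xK^{\zeta^{xy}}$. No site is parallel to both $x$ and $y$, so $S(\zeta^{xy})=S(\zeta^x)\cup S(\zeta^y)$.
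\end{proof}

\begin{lemma}\label{count_lemma}
For $M>0$ and $\zeta\in\{0,1\}^W$, let $R_M(\zeta)=\{y\in R(\zeta):\Phi(\zeta^y)\leq M\}$. Then
\[
\sum_{y\in R_M(\zeta)}\frac1{n(\zeta^y)}\leq1+2M.
\]
\end{lemma}
\begin{proof}
We may assume that $R_M(\zeta)$ is not empty. Choose $x$ in it with $n(\zeta^x)$ minimal. There are at most $n(\zeta^x)$ terms with $y\in S(\zeta^x)$, and each is at most $1/n(\zeta^x)$. For every other term, Claim \ref{square_claim} gives $y\in R(\zeta^x)$ and $n(\zeta^{xy})\leq2n(\zeta^y)$. These terms therefore add up to at most $2\Phi(\zeta^x)\leq2M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{graph_thm}]
If $\Sigma$ is finite, then $F(K)$ contains a finitely supported eigenfunction. So $E$ is an eigenvalue, and the whole eigenspace is supported in $\Sigma$. Hence it suffices to show, for every finite $k\geq2$ and every $\epsilon>0$, that
\[
A=D_\epsilon\cap\{N=k\}\cap\{\Sigma\text{ is infinite}\}
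\]
is a $\nu$-null set. Suppose that $\alpha=\nu(A)>0$. Put $M=4/(\kappa\alpha)$, and let $\theta>0$.

Since $\nu$ is finite, there is a Borel set $A'$, determined by $E$ and the coins in a finite set $U$, with $\nu(A\triangle A')\leq\theta$. Since $\Sigma$ is infinite on $A$, there is a finite set $W$, disjoint from $U$, with $\nu(A\cap\{\Sigma\cap W=\emptyset\})\leq\alpha/4$. With this $W$, let
\[
A_0=A\cap A'\cap\{n\geq1\}\cap\{\Phi\leq M\}.
\]
By Claim \ref{mean_claim} and Markov's inequality, $\nu(A_0)\geq\alpha/2-\theta$.

Let $(\eta,\xi,E)\in A_0$ with $w(\eta)>0$, let $x\in S(\eta)$, and put $\zeta=\eta^x$. Then $x\in R_M(\zeta)$. The point $(\zeta,\xi,E)$ belongs to $A'$, because $x\notin U$. It does not belong to $A$, because $w(\zeta)>0$ and $\rank K^\zeta=k-1$. Suppressing $(\xi,E)$, we get from \eqref{transport_eq} and Lemma \ref{count_lemma} that
\begin{align*}
\sum_{\eta\in A_0}\PP(\eta)w(\eta)&=\sum_{\eta\in A_0}\ \sum_{x\in S(\eta)}\frac{\PP(\eta)w(\eta)}{n(\eta)}\\
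&\leq\frac1{\kappa\epsilon}\sum_{\zeta\in A'\setminus A}\PP(\zeta)w(\zeta)\sum_{x\in R_M(\zeta)}\frac1{n(\zeta^x)}
\leq\frac{1+2M}{\kappa\epsilon}\sum_{\zeta\in A'\setminus A}\PP(\zeta)w(\zeta).
\end{align*}
Integrating gives $\alpha/2-\theta\leq(1+2M)\theta/(\kappa\epsilon)$. This is false for small $\theta$.
\end{proof}

\section{Proof of Theorem \ref{uc_thm}}
In this section $G=\Z^d$ with $d\geq2$. The constants $c,C$ depend only on $d$ and $\kappa$, and may change from line to line. We write $s=\lceil\log L\rceil$.

A solution in $B_L$ has only $O(L^{d-1})$ free parameters. We will see that each place where the support meets the zero set uses up one of them with probability at least $\kappa$. This bounds the boundary of the support, and the isoperimetric inequality then forces the support to be large.

\subsection{The Initial Value Problem}
Write $x=(x_1,x')$ and $\ell(x)=x_1+\dots+x_d$. Fix $E$ and an integer $t$. Equation \eqref{ev_eq} at the site $y$ reads
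\begin{equation}\label{rec_eq}
a_{y,y+e_1}u(y+e_1)=(E-b_y)u(y)-\sum_{x\sim y,\ x\neq y+e_1}a_{xy}u(x).
\end{equation}
Any data on the two layers $x_1=t$ and $x_1=t+1$ extend uniquely, by \eqref{rec_eq}, to the half-space $x_1\geq t$. We call the extension the \emph{forward solution} of these data.

\begin{claim}\label{dep_claim}
Let $u$ be the forward solution of fixed data.
\begin{enumerate}
\item $u(x)$ depends on $b_y$ only if $|x'-y'|_1<x_1-y_1$. In particular, it does so only if $\ell(y)<\ell(x)$.
\item $u(x)$ is an affine function of the entries $b_y$ with $\ell(y)=\ell(x)-1$. If such a site satisfies $y_1\geq t+1$ and $y_i\geq x_i$ for all $i\geq2$, then the coefficient of $b_y$ is a non-zero multiple of $u(y)$.
\end{enumerate}
\end{claim}
\begin{proof}
The first part follows by induction on $x_1$. For the second, consider \eqref{rec_eq} at a site with $\ell(y)=\ell(x)-1$. On the right side, only $b_y$ and the values $u(y+e_i)$, $i\geq2$, depend on the entries in question. So $b_y$ enters $u(y+e_1)$ with coefficient $-u(y)/a_{y,y+e_1}$. From there it is passed along steps $e_1-e_i$, each of which contributes a negative factor. Under the stated condition there is at least one such path from $y+e_1$ to $x$. All these paths have the same length, so they do not cancel.
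\end{proof}

A \emph{base} at scale $L$ is a set $B_{8L}\cap\{x:x_1\in\{t,t+1\}\}$ with $-3L\leq t\leq-2L-2$. It has $n_L=2(16L+1)^{d-1}$ sites. Data on a base are extended by zero to the rest of the two layers. Since \eqref{rec_eq} moves at most one step sideways per layer, every solution on $\Z^d$ agrees on $B_{2L}$ with the forward solution of its restriction to any base. The same definitions apply with any of the $2d$ unit vectors in place of $e_1$.

All our exceptional events will be finite unions of events of the following form: there are data, supported in a given subset of a base, whose forward solution has a given support in $B_{2L}$. We call such unions \emph{support events}.

\begin{claim}\label{energy_claim}
Let $\mathcal B_L(E)$ be support events, defined by the same conditions for all $E$, such that $\sum_L\PP(\mathcal B_L(E))<\infty$ for each $E$. Then almost surely, for every $E\in\R$, only finitely many of them occur.
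\end{claim}
\begin{proof}
Let $\mathbb F$ be the countable field generated by the numbers $a_{xy}$, $\beta_x^0$ and $\beta_x^1$. For fixed coins, $u(x)$ is a linear functional of the data, with coefficients in $\mathbb F[E]$. A set $S\subset B_{2L}$ occurs as a support if and only if none of the functionals $u(x)$, $x\in S$, lies in the span of the functionals $u(z)$, $z\in B_{2L}\setminus S$. This is a condition on ranks of matrices over $\mathbb F[E]$. Hence $\mathcal B_L(E)$ is the same event for all $E$ which are transcendental over $\mathbb F$. Apply the Borel--Cantelli lemma to one such $E$ and to each of the countably many algebraic ones.
\end{proof}

Given a set $Z$, an \emph{entry of $u$ into $Z$} (in the direction $e_1$) is a site $y$ with $u(y)\neq0$ and $y+e_1\in Z$.

\begin{lemma}\label{entry_lemma}
Fix $E$, a $k$-dimensional space $\mathcal A$ of data, a finite set $Z\subset\{x_1\geq t+2\}$, and an integer $n\geq2k/\kappa$. The probability that some forward solution with data in $\mathcal A$ vanishes on $Z$ and has at least $n$ entries into $Z$ is at most $e^{-\kappa n/8}$.
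\end{lemma}
\begin{proof}
List $Z$ as $z_1,z_2,\ldots$ in non-decreasing order of the first coordinate, and put $y_i=z_i-e_1$. Let $\mathcal A_i\subset\mathcal A$ consist of the data whose forward solution vanishes at $z_j$ for all $j<i$. Call step $i$ \emph{active} if $u(y_i)\neq0$ for some data in $\mathcal A_i$.

Let $\mathcal F_i$ be generated by all the coins except those at $y_j$, $j\geq i$. By Claim \ref{dep_claim}, $\mathcal A_i$ and the functional $u(y_i)$ are $\mathcal F_i$-measurable, and $u(z_i)+b_{y_i}u(y_i)/a_{y_i,z_i}$ is too. At an active step, choose data in $\mathcal A_i$ with $u(y_i)\neq0$. Then $u(z_i)$ vanishes for at most one value of the coin at $y_i$. So at an active step, given $\mathcal F_i$, we have $\dim\mathcal A_{i+1}<\dim\mathcal A_i$ with probability at least $\kappa$.

On the event in the lemma there are at least $n$ active steps, while the dimension drops at most $k$ times. Its probability is therefore at most $\PP(\mathrm{Bin}(n,\kappa)\leq\kappa n/2)\leq e^{-\kappa n/8}$, by Chernoff's bound.
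\end{proof}

\subsection{The Boundary of the Support}
For $A\subset B_L$, let $\partial A$ be the set of edges joining $A$ to $B_L\setminus A$.

\begin{prop}\label{perim_prop}
Almost surely, for every $E$ there is $L_1$ with the following property. For every solution $u$ at energy $E$, with support $\Sigma$, there are sets $\Sigma_L\subset B_L$, $L\geq L_1$, such that
\begin{enumerate}
\item $\Sigma\cap B_L\subset\Sigma_L\subset\Sigma_{L+1}$;
\item every point of $\Sigma_L$ is within $\ell^1$-distance $C\log L$ of $\Sigma$;
\item $|\partial\Sigma_L|\leq C\left(L^{-d}|\Sigma\cap B_{8L}|\right)^{1-\frac1{2d}}L^{d-1}$.
\end{enumerate}
\end{prop}

To produce entries we use the following observation.

\begin{claim}\label{touch_claim}
Suppose that a solution $u$ vanishes on the ball $\{x:|x-x_0|_1\leq\rho\}$, where $\rho$ is an integer, but not on the sphere $\{x:|x-x_0|_1=\rho+1\}$. Then, in one of the $2d$ directions, $u$ has at least $(\rho+1)/d$ entries into the ball.
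\end{claim}
\begin{proof}
Take $x_0=0$ and a site $y$ on the sphere with $u(y)\neq0$. By symmetry, assume that $y_1\leq-(\rho+1)/d$. Every site of the support on the sphere with negative first coordinate is an entry in the direction $e_1$. Suppose that $y_1\leq-2$. Both $y+e_1$ and $y+2e_1$ lie in the ball, so the equation at $y+e_1$ shows that $u$ is non-zero at some site $y+e_1\pm e_i$, $i\geq2$. This site lies on the sphere, and its first coordinate is $y_1+1$. Iterating, we find $|y_1|$ entries.
\end{proof}

\begin{proof}[Proof of Proposition \ref{perim_prop}]
Let $r\geq2$ be an integer, to be fixed in Step 3 in terms of $d$ and $\kappa$. We may assume that $u\neq0$.

\emph{Step 1: coarse graining.} In a second copy of $\Z^d$, let
\[
O=\{q:\dist_1(rq,\Sigma)\leq dr\}.
\]
Every $q\in O$ is joined to infinity by a nearest-neighbor path in $O$. Indeed, take $y\in\Sigma$ with $|rq-y|_1\leq dr$. Moving $q$ one step at a time while decreasing $|rq-y|_1$, we reach a point with $|rq-y|_1\leq dr/2$. The equation at $y+e_1$ gives a site of $\Sigma$ within $\ell^1$-distance $2$ of $y$ which has a larger first coordinate. Since $dr/2+2\leq dr$, we can repeat the procedure with this site.

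Call two edges adjacent if they are sides of a common unit square. The edges between $O$ and its complement split into connected components, which we call \emph{contours}. We use a parity argument, as in \cite{Tim}. A contour $\gamma$ contains an even number of sides of each unit square, and so an even number of edges of each cycle. It is therefore the edge boundary of a set $H_\gamma$. If $\gamma$ is finite, the complement of its bounding box is connected, so we may take $H_\gamma$ inside this box. Then $H_\gamma\cap O=\emptyset$, because a path in $O$ to infinity does not cross $\gamma$. Put
\[
O_L=O\cup\bigcup_{|\gamma|<s}H_\gamma.
\]
These sets increase with $L$. Every point of $O_L$ is within $\ell^1$-distance $ds$ of $O$. The outer endpoints of the boundary edges of each $H_\gamma$ lie in $O$, so every boundary edge of $O_L$ belongs to a contour with at least $s$ edges.

Let $\pi(x)$ be obtained from $x/r$ by rounding each coordinate toward zero, and define
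\[
\Sigma_L=\{x\in B_L:\pi(x)\in O_L\}.
\]
Since $|x-r\pi(x)|_1\leq dr$, properties 1 and 2 hold. For each boundary edge of $O_L$ in the cube $|q|_\infty\leq L/r$, choose a connected set of exactly $s$ edges of its contour which contains it. Let $\Gamma$ be the union of these sets, and let $m=|\Gamma|$. Then
\begin{equation}\label{gamma_eq}
|\partial\Sigma_L|\leq(2r)^{d-1}m.
\end{equation}
If $m=0$ we are done. Otherwise $m\geq s$, and every component of $\Gamma$ has at least $s$ edges.

\emph{Step 2: entries.} Each edge of $\Gamma$ has an endpoint $q\notin O$, and $\dist_1(rq,\Sigma)=\rho_q+1$ with $dr\leq\rho_q<(d+1)r$. Let $Z$ be the union of the balls $\{x:|x-rq|_1\leq\rho_q\}$. For large $L$, the set $Z$ and its neighbors lie in $B_{2L}$. The solution $u$ vanishes on $Z$, and by Claim \ref{touch_claim} it has at least $r$ entries into each ball, in some direction.

There are at least $m/(2d)$ distinct centers $q$, and a given site is within distance $(d+1)r$ of at most $(2d+3)^d$ of the points $rq$. Hence, in one direction, $u$ has at least $c_0rm$ entries into $Z$, where $c_0=(2d)^{-2}(2d+3)^{-d}$. By averaging over $t$, there is a base for this direction which meets $\Sigma$ in a set $Y$ with
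\begin{equation}\label{base_eq}
|Y|\leq\frac{2|\Sigma\cap B_{8L}|}{L-1}.
\end{equation}

\emph{Step 3: the union bound.} In this step the constants do not depend on $r$. Let $\beta=1/(2d)$, and call a subset $Y$ of a base \emph{$m$-small} if $|Y|^{1-\beta}n_L^\beta\leq m$. Such a set has at most $m$ elements. If $k\geq1$ is the largest size allowed, a base has at most
\[
(en_L/k)^k\leq\exp\left(\beta^{-1}k(en_L/k)^\beta\right)\leq e^{Cm}
\]
$m$-small subsets. The number of bases is at most $2dL\leq2de^m$.

Consider all sets of $m$ edges in the cube $|q|_\infty\leq L/r+s+1$ whose components have at least $s$ edges each. There are at most $m/s$ components, so one edge in each of them can be chosen in at most $m(CL^d)^{m/s}\leq C^m$ ways. Their sizes and shapes can then be chosen in at most $C^m$ ways. Choosing an endpoint and a radius for each edge, we obtain a deterministic list of at most $(Cr)^m$ sets, which contains every $Z$ that can arise in Step 2.

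Let $\mathcal B_L(E)$ be the event that, for some $m\geq s$, some $Z$ in this list and some $m$-small subset $Y$ of a base, there is a forward solution with data supported in $Y$ which vanishes on $Z$ and has at least $c_0rm$ entries into $Z$. This is a support event. If $c_0r\geq2/\kappa$, Lemma \ref{entry_lemma} gives
\[
\PP(\mathcal B_L(E))\leq\sum_{m\geq s}(Cr)^me^{-\kappa c_0rm/8}.
\]
Fix $r$ so large that each term is at most $e^{-2m}$. The sum is then $O(L^{-2})$, and Claim \ref{energy_claim} applies.

When $\mathcal B_L(E)$ does not occur, the set $Y$ of Step 2 is not $m$-small. That is, $m<|Y|^{1-\beta}n_L^\beta$. Together with \eqref{gamma_eq} and \eqref{base_eq}, this gives property 3.
\end{proof}

\subsection{Zeros Inside the Support}
We next show that $\Sigma$ fills almost all of $\Sigma_L$. Let
\[
h=2s^2+1,\qquad n=h^4,\qquad\varrho=2h^6,\qquad Q_z=z+B_\varrho.
\]
Call $z$ a \emph{surrounded zero} of $u$ if $u(z)=0$ and every point of $Q_z$ is within $\ell^1$-distance $s^2$ of $\supp u$.

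\begin{prop}\label{zero_prop}
Almost surely, for every $E$, the number of surrounded zeros in $B_L$ is $o(L^d)$, uniformly over all solutions at energy $E$.
\end{prop}

We use the Kolmogorov--Rogozin inequality \cite{Rog} in the following form. If an affine function of the coins has at least $n$ non-zero coefficients, then it vanishes with probability at most $C/\sqrt n$.

Work with the base given by $t=-3L$ in the direction $e_1$, and take $L$ large. For $z\in B_L$ and $1\leq j\leq h$, put
\[
T_j=\{x\in Q_z:\ \ell(x)=\ell(z)-j,\ \ x_2\geq z_2+2nj,\ \ x_i\geq z_i\text{ for }i\geq3\}.
\]
All these sites satisfy $x_1<z_1$. For a forward solution $u$, let $G_0$ be the event that $u(z)\neq0$, and for $1\leq j\leq h$ let $G_j$ be the event that $|T_j\cap\supp u|\geq n$. Define
\[
A_z(u)=\bigcup_{j=0}^{h-1}(G_{j+1}\setminus G_j).
\]

\begin{lemma}\label{window_lemma}
If $z$ is a surrounded zero of $u$, then $A_z(u)$ occurs. For fixed data, the probability of $A_z(u)$ given the coins outside $Q_z$ is at most $C/h$.
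\end{lemma}
\begin{proof}
Consider the $\ell^1$-balls of radius $s^2$ whose centers $x$ satisfy
\[
\ell(x)=\ell(z)-s^2-1,\qquad x_2=z_2+2nh+ph,\qquad x_i=z_i+s^2\ \ (i\geq3),
\]
for $p=1,\ldots,nh$. They are disjoint, and for large $L$ they lie in $T_1\cup\dots\cup T_h$. If $z$ is a surrounded zero, each of them meets the support. So $G_j$ occurs for some $j\geq1$, while $G_0$ does not. This proves the first statement.

For the second, fix $j<h$ and condition on all the coins outside $T_{j+1}$. By Claim \ref{dep_claim}, this determines $u$ on $T_{j+1}$. Suppose that $G_{j+1}$ occurs. If $j\geq1$, consider the $2n$ sites
\[
x=z-je_1+p(e_2-e_1),\qquad2nj\leq p<2n(j+1),
\]
which belong to $T_j$. If $j=0$, consider the single site $x=z$. Every $y\in T_{j+1}$ satisfies $\ell(y)=\ell(x)-1$ and $y_i\geq x_i$ for $i\geq2$. By Claim \ref{dep_claim}, $u(x)$ is an affine function of the remaining coins with at least $n$ non-zero coefficients, so it vanishes with probability at most $C/\sqrt n$. If $G_j$ fails, then $u$ vanishes at no fewer than half of the sites considered. Markov's inequality bounds the probability of this by $2C/\sqrt n=2C/h^2$. It remains to sum over $j$.
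\end{proof}

\begin{proof}[Proof of Proposition \ref{zero_prop}]
Fix $E$ and a rational $\theta\in(0,1)$. Split $B_L$ into residue classes modulo $4\varrho$. Let $M$ be the largest size of a class, and put $m=\lceil\theta M\rceil$. Let $\mathcal B_L(E)$ be the support event that some forward solution, with data on our base, has $m$ surrounded zeros in one class. Outside this event, every solution has at most $\theta M(4\varrho)^d\leq C\theta L^d$ surrounded zeros in $B_L$. By Claim \ref{energy_claim}, it suffices to show that these events have summable probabilities.

Fix sites $z_1,\ldots,z_m$ of one class, listed in non-decreasing order of the first coordinate. Let $\mathcal A_i$ be the space of data whose forward solution vanishes at $z_j$ for all $j<i$. Choose generic data in $\mathcal A_i$, and let $u_i$ be their forward solution. Here generic means that, for every value of the coins, the support of $u_i$ in $B_{2L}$ contains that of every forward solution with data in $\mathcal A_i$. Only finitely many coins matter, so this amounts to avoiding finitely many proper subspaces. We make the choice depend only on the subspace $\mathcal A_i$.

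For $j<i$, the values of a forward solution at sites $x\in Q_{z_j}$ with $x_1\leq(z_j)_1$ do not depend on the coins in $Q_{z_i}$. Indeed, by Claim \ref{dep_claim}, dependence on $y\in Q_{z_i}$ would give $|x'-y'|_1<x_1-y_1\leq\varrho$, and hence $|z_i-z_j|_\infty\leq3\varrho$. So $\mathcal A_i$ and the events $A_{z_j}(u_j)$, $j<i$, are determined by the coins outside $Q_{z_i}$. By Lemma \ref{window_lemma} and successive conditioning,
\[
\PP\Big(\bigcap_{i\in I}A_{z_i}(u_i)\Big)\leq(C/h)^{|I|}\qquad\text{for every }I\subset\{1,\ldots,m\}.
\]

Suppose that all the $z_i$ are surrounded zeros of one forward solution $u$. Its data lie in every $\mathcal A_i$, so in $B_{2L}$ the support of $u_i$ contains that of $u$. Therefore, for each $i$, either $z_i$ is a surrounded zero of $u_i$, or $u_i(z_i)\neq0$ and $\dim\mathcal A_{i+1}<\dim\mathcal A_i$. The second case happens at most $n_L$ times, and $n_L\leq m/2$ for large $L$, because $\varrho=O((\log L)^{12})$. So $A_{z_i}(u_i)$ occurs for at least $m/2$ indices. Summing over these indices and over the choice of the sites,
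\[
\PP(\mathcal B_L(E))\leq(4\varrho)^d\,2^M\,2^m\,(C/h)^{m/2}\leq e^{-M}
\]
for large $L$, since $h\to\infty$. This is summable in $L$.
\end{proof}

\subsection{Conclusion of the Proof}
\begin{proof}[Proof of Theorem \ref{uc_thm}]
Fix coins for which Propositions \ref{perim_prop} and \ref{zero_prop} hold, and fix $E$. All estimates below are uniform over solutions $u$ at energy $E$.

By property 3, $|\partial\Sigma_L|\leq CL^{d-1}$. Hence all but $O(\varrho^dL^{d-1})$ sites $z\in\Sigma_L$ satisfy $Q_z\subset\Sigma_L$. By property 2, for large $L$ any such site which is not in $\Sigma$ is a surrounded zero. Thus
\begin{equation}\label{fill_eq}
|\Sigma_L\setminus\Sigma|=o(L^d).
\end{equation}

For the first part we iterate the isoperimetric inequality, as in De Giorgi's density estimate for minimal surfaces. Every $A\subset B_L$ satisfies $\min(|A|,|B_L\setminus A|)^{1-1/d}\leq C|\partial A|$ (see \cite{BL}). Let $\alpha_j=|\Sigma_{8^j}|/|B_{8^j}|$ and $\vartheta=(2d-2)/(2d-1)<1$. If $\alpha_j\leq1/2$, properties 1 and 3 give
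\[
\alpha_j^{1-\frac1d}\leq C\alpha_{j+1}^{1-\frac1{2d}}.
\]
If $\alpha_j>1/2$, property 1 gives $\alpha_{j+1}\geq8^{-d}/2$. In both cases $\alpha_{j+1}\geq c\,\alpha_j^\vartheta$, with $c\leq1$. Choose $j$ with $8^j\geq\max(R,L_1)$. If $u$ does not vanish identically on $B_R$, then $\alpha_j\geq|B_{8^j}|^{-1}$, and so
\[
\alpha_{j+i}\geq c^{1/(1-\vartheta)}|B_{8^j}|^{-\vartheta^i}\qquad(i\geq0).
\]
The right side does not depend on $u$ and tends to $c^{1/(1-\vartheta)}$. With \eqref{fill_eq}, this proves the first part when $L$ is a power of $8$. The general case follows after dividing $\delta$ by $8^d$.

For the second part, let $(x,y)\in\mathcal P_{L,t}$ with $u(x)=0$ and $u(y)\neq0$. By \eqref{fill_eq}, only $o(L^{2d})$ pairs have $x\in\Sigma_L$. For each of the others, the path from $x$ to $y$ which adjusts one coordinate at a time crosses $\partial\Sigma_L$. For a given value of $y-x$, each edge lies on at most $dtL$ of these paths. So there are at most $(2tL+1)^d\cdot dtL\cdot CL^{d-1}$ such pairs, as required.

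Finally, we remove the conditioning of Section \ref{coin_sec}. The set of pairs $(b,E)$ for which infinitely many of our exceptional events occur is Borel, and its definition does not involve the $\beta$'s. Its projection to the space of potentials is therefore universally measurable, and it is null by Fubini's theorem.
\end{proof}

\section{Proof of Theorem \ref{main_thm}}
A finitely supported solution on $\Z^d$ vanishes on two consecutive layers below its support, so it vanishes identically by \eqref{rec_eq}. Theorem \ref{graph_thm} therefore gives $\nu(2\leq N<\infty)=0$. If $d=1$, the space of solutions is two-dimensional and we are done. For $d\geq2$, it remains to show that
\[
A=D_\epsilon\cap\{N=\infty\}
\]
is $\nu$-null for every $\epsilon>0$. The conclusions of Theorem \ref{uc_thm} hold at $\nu$-almost every $(\omega,E)$, since they hold for all $E$ at once.

Fix $t\in(0,1)$, and define
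\begin{align*}
X_L&=\#\{(x,y)\in\mathcal P_{L,t}:x,y\in\Sigma\text{ and }x,y\text{ are not parallel}\},\\
Y_L&=\#\{(x,y)\in\mathcal P_{L,t}:x\notin\Sigma,\ y\in\Sigma\}.
\end{align*}

\begin{claim}\label{dust_claim}
$\liminf_{L\to\infty}L^{-2d}X_L\geq\delta^2(t/4)^d$ at $\nu$-almost every point of $A$.
\end{claim}
\begin{proof}
Fix $k\geq1$ and a subspace $U\subset F(K)$ of dimension $k+1$. There is $R$ such that no non-zero element of $U$ vanishes identically on $B_R$. Given $L$, take the $k$ parallel classes which have the largest intersections with $B_L$. Vanishing on a class is one linear condition, so some non-zero $u\in U$ vanishes on all of them. Let $S=B_L\cap\supp u\subset\Sigma$. By the first part of Theorem \ref{uc_thm}, $|S|\geq\delta L^d$ for large $L$. By the choice of the classes, each site of $S$ is parallel to at most $|B_L|/k$ sites of $B_L$.

Partition $B_L$ into at most $(4/t)^d$ boxes of $\ell^\infty$-diameter at most $tL$. By the Cauchy--Schwarz inequality, at least $(t/4)^d|S|^2$ ordered pairs of sites of $S$ lie in a common box. At most $|B_L|^2/k$ of these pairs are parallel. Hence the lower limit is at least $\delta^2(t/4)^d-2^{2d}/k$, and $k$ is arbitrary.
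\end{proof}

\begin{proof}[Proof of Theorem \ref{main_thm}]
Suppose that $x,y\in\Sigma$ are not parallel. By \eqref{rule_eq} and \eqref{proj_eq}, reversing the coin at $x$ removes $x$ from $\Sigma$ and leaves $y$ in it. Using \eqref{disint_eq} and \eqref{transport_eq} with $W=\{x\}$, we obtain
\[
\nu\big(D_\epsilon\cap\{x,y\in\Sigma\text{ are not parallel}\}\big)\leq(\kappa\epsilon)^{-1}\,\nu(x\notin\Sigma,\ y\in\Sigma).
\]
Summing over $\mathcal P_{L,t}$ gives
\begin{equation}\label{final_eq}
\int_AX_L\,d\nu\leq(\kappa\epsilon)^{-1}\int Y_L\,d\nu.
\end{equation}
A generic element of $F(K)$ is a solution whose support in $B_L$ is $\Sigma\cap B_L$. By the second part of Theorem \ref{uc_thm}, $\limsup L^{-2d}Y_L\leq Ct^{d+1}$ almost everywhere. The functions $L^{-2d}X_L$ and $L^{-2d}Y_L$ are uniformly bounded, so Fatou's lemma applies to both sides of \eqref{final_eq}. With Claim \ref{dust_claim}, it yields
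\[
\delta^2(t/4)^d\,\nu(A)\leq(\kappa\epsilon)^{-1}Ct^{d+1}.
\]
Letting $t\to0$, we get $\nu(A)=0$. Thus $\nu(N\geq2)=0$, which means that almost surely $N_J(E)=1$ for $\mu_s$-almost every $E$. Every eigenvalue is an atom of $\mu_s$, so every eigenvalue is simple.
\end{proof}

\section{Remarks}
\subsection{Star-like graphs and strips}
On a star-like graph, the vertices of the finite part form a cyclic set \cite[Section 2.3]{Lev}. On a strip $\Z\times G_0$ with $G_0$ finite, two consecutive layers form a cyclic set. In both cases the multiplicity is finite. Strips and star graphs also have no finitely supported eigenfunctions. Theorem \ref{graph_thm} therefore gives the following.

\begin{cor}
Assume \eqref{nd_eq}. On a star-like graph, almost surely the singular continuous spectrum is simple, and every multiple eigenvalue has only finitely supported eigenfunctions. On a star graph or a strip, almost surely the whole singular spectrum is simple.
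\end{cor}

Thus the singular continuous multiplicity $m-1$ found in \cite{LM} does not survive any random perturbation satisfying \eqref{nd_eq}.

None of the alternatives in Theorem \ref{graph_thm} can be omitted. Take $a\equiv1$ and an i.i.d.\ Bernoulli potential, and attach three leaves to one vertex of a half-line. With positive probability the leaves carry the same value $v$. The functions on these leaves with sum zero are then eigenfunctions, and $v$ is a multiple eigenvalue of finite multiplicity. If three leaves are attached to every vertex, the multiplicity is almost surely infinite.

\subsection{The absolutely continuous spectrum}
The following complement to Theorem \ref{main_thm} is much easier, and may be known to experts.

\begin{prop}\label{ac_prop}
Let $G=\Z^d$ and $a\equiv1$, and let the $b_x$ be i.i.d.\ and non-constant. Then almost surely $N_J=\infty$ almost everywhere with respect to the absolutely continuous part of the spectral measure.
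\end{prop}
\begin{proof}
For Lebesgue-almost every $E$, the limits $g(x,y)=\langle\delta_x,(J-E-i0)^{-1}\delta_y\rangle$ exist almost surely. The absolutely continuous part of $\mu_{xy}$ has density $\pi^{-1}\im g(x,y)$. By Fubini's theorem, it suffices to fix such an $E$ and show that the rank of $\im g$ is almost surely $0$ or almost surely infinite. By ergodicity, this rank is almost surely constant.

Replace $b_x$ by an independent copy $b_x+\lambda$, and let $g'$ be the new kernel. Then
\[
\big(1+\lambda g(x,x)\big)\big(g(0,0)-g'(0,0)\big)=\lambda g(0,x)^2.
\]
As $x\to\infty$, $g(0,0)-g'(0,0)\to0$ in probability, since $g(0,0)$ is approximable in probability by functions of finitely many entries. The law of $g(x,x)$ does not depend on $x$. Also, for some $c>0$, we have $|\lambda|\geq c$ with probability at least $c$ given $b$. Hence $g(0,x)\to0$ in probability.

If the rank is not $0$, then $p=\PP(\im g(0,0)>\theta)>0$ for some $\theta>0$. Take $n$ sites so far apart that, with probability at least $1-p/4$, all entries of $g$ between distinct ones are smaller than $\theta/n$ in modulus. With probability at least $p/2$, at least $pn/2$ of the diagonal entries of $\im g$ at these sites exceed $\theta$. On the intersection of the two events, $\im g$ has a strictly diagonally dominant submatrix of size at least $pn/2$. Since $n$ is arbitrary, the rank is infinite.
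\end{proof}

For the Anderson model with any non-constant single-site law, the multiplicity is therefore $1$ on the singular spectrum and $\infty$ on the absolutely continuous spectrum. In particular, the spectrum is almost surely purely singular if and only if $J$ almost surely has a cyclic vector.

\subsection{Limits of the results}
The positive density in Theorem \ref{uc_thm} cannot be improved to full density. On $\Z^2$, for any potential and any energy, \eqref{ev_eq} can be solved one diagonal at a time to give a non-zero solution which vanishes on $\{x_1+x_2<0\}$.

We leave three questions open. For absolutely continuous laws, each $\delta_x$ is almost surely cyclic for the singular part of the Anderson model \cite{Sim1,JL}; we have not proved this for laws with atoms. Our arguments do not give a quantitative version of Theorem \ref{uc_thm}, or a lower bound on the gaps between eigenvalues. Finally, we do not know whether infinite singular continuous multiplicity can occur, under \eqref{nd_eq}, on some graph of bounded degree.

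\end{document}
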